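\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\fA}{\mathfrak A}
\newcommand{\bR}{\mathbb R}
\newcommand{\bx}{\mathbf x}
\newcommand{\ba}{\mathbf a}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\al}{\alpha}
\newcommand{\rest}{\upharpoonright}
\DeclareMathOperator{\dom}{dom}

\begin{document}

\begin{center}
{\Large\bf Charged States, the Vacuum and the Bekenstein Bound\\[8pt]
in Local Quantum Field Theory}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
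\end{center}

\bigskip\noindent
{\small{\bf Abstract:}
We prove a Bekenstein bound for arbitrary states of a local quantum field theory in four or more spacetime dimensions. On the observables of a double cone of radius $R$, the entropy of a state of mean energy $E$ relative to the vacuum is at most $CRE$. The constant depends on the dimension alone, and $C=648$ will do in four dimensions. The state need not be localized and may carry any charge. The proof uses only locality, translation covariance and the spectrum condition. In three spacetime dimensions the statement is false.

The existence of the vacuum is part of the conclusion. We show that every factorial representation of positive energy tends to a pure vacuum state at spacelike infinity and is locally quasi-equivalent to the corresponding vacuum representation. No mass gap or phase space condition is required.}

\tableofcontents

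\section{Introduction}

Seen from inside a small laboratory, a state of small energy should be hard to tell from the vacuum. This expectation underlies two parts of quantum field theory that are seldom discussed together.

One is the theory of superselection sectors. In their general formulation of it, Guido, Longo, Roberts and Verch \cite[Secs.~1.1, 1.2]{GLRV} postulate a collection of locally equivalent representations, pick one as a reference, and select charged representations by their agreement with the reference away from the charge. In Minkowski space the basic physical requirement is positivity of the energy. One would like to deduce from it that a reference representation exists, that local equivalence holds, and that charged states resemble the reference state at large distances. The main obstacle has been the possible presence of massless particles.

The other is black hole thermodynamics. From the generalized second law, Bekenstein \cite{Bek} inferred that a system of radius $R$ and energy $E$ can hold an entropy of at most $2\pi RE$, whatever it is made of. Newton's constant does not occur in this bound, so it ought to be a theorem of quantum field theory in flat space.

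In this paper we prove an inequality that bears on both. In four spacetime dimensions it reads
\begin{equation}\label{main}
 S(\vp\,\|\,\om_0)_{\cA(\cO_R)}\ \le\ 648\,R\,\vp(H).
\end{equation}
Here $\vp$ is any normal state of any factorial representation of positive energy, $H$ is the Hamiltonian, and $\om_0$ is a vacuum state which we construct from the representation. The left side is the relative entropy on the algebra of a double cone of radius $R$.

\subsection{General Setting}

We write points of $\bR^{1+s}$ as $x=(x^0,\bx)$, identify $\bx$ with $(0,\bx)$, and put $\hbar=c=1$. {\it Throughout, $s\ge3$} unless the contrary is stated. The norm $\|x\|=|x^0|+|\bx|$ has the double cones $\cO_R=\{x:\|x\|<R\}$ as its open balls. To each translate $\cO$ of some $\cO_R$ there is assigned a von Neumann algebra $\cA(\cO)$ on a Hilbert space $\cH$, subject to three assumptions.

\begin{itemize}
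\item[(I)] {\it Isotony and locality:} $\cA(\cO_1)\subset\cA(\cO_2)$ if $\cO_1\subset\cO_2$, and the two algebras commute if $\cO_1$ and $\cO_2$ are spacelike separated.
\item[(II)] {\it Covariance and spectrum condition:} There is a continuous unitary representation $U(x)=e^{i(x^0H-\bx\cdot\mathbf P)}$ with $H\ge|\mathbf P|$ such that $\al_x={\rm Ad}\,U(x)$ maps $\cA(\cO)$ onto $\cA(\cO+x)$.
\item[(III)] {\it Factoriality:} The von Neumann algebra $\cM$ generated by all the $\cA(\cO)$ is a factor.
\end{itemize}

Assumption (III) holds in particular in a single superselection sector. We do not assume an invariant vector, Lorentz covariance, additivity, duality, or any restriction on the number of particle species.

The norm closure of $\bigcup_\cO\cA(\cO)$ is denoted by $\cA$. By a {\it state of finite energy} we mean a normal state $\vp$ of $B(\cH)$ with $\vp(H)<\infty$. These states are norm dense among the normal states.

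\subsection{Positive Energy and the Selection of Representations}

Borchers \cite{Bor} proposed positivity of the energy as the criterion for selecting representations. With massless particles it admits many representations containing no vacuum vector \cite{BHS}, and it does not imply the localization criterion of Doplicher, Haag and Roberts \cite{DHR}; see \cite{Haag} for a discussion.

For representations with an isolated massive particle, Buchholz and Fredenhagen \cite{BF} constructed a vacuum at spacelike infinity and proved that the charge is localizable in spacelike cones. Without a mass gap, the asymptotic vacuum was studied by Buchholz and Wanzenberg \cite{BW} under a condition of timelike asymptotic abelianness, and by Dybalski \cite{Dyb} under a nuclearity condition.

We show that (I--III) suffice for the following. The translates $\al_\bx(A)$ of every observable converge weakly to $\om_0(A)1$, where $\om_0$ is a pure vacuum state (Theorem~\ref{vac}). The representation induced by $\om_0$ is locally quasi-equivalent to the given one (Corollary~\ref{loceq}). Finally, every normal state approaches $\om_0$ in norm on distant double cones of fixed size (Corollary~\ref{far}).

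\subsection{Relative Entropy and the Bekenstein Bound}

Let $\vp,\om$ be normal states of a von Neumann algebra in standard form, and let $\xi_\vp$ be the vector representing $\vp$ in the natural cone. Let $\nu$ be the spectral measure of the relative modular operator $\Delta_{\om,\vp}$ in $\xi_\vp$. It is a probability measure on $[0,\infty)$ with $\int\lambda\,d\nu\le1$. Araki's relative entropy \cite{Ara,OP} is
\begin{equation}\label{defS}
 S(\vp\|\om)=-\int\log\lambda\;d\nu(\lambda)\ \in[0,\infty].
\end{equation}
For density matrices this is ${\rm Tr}\,\vp(\log\vp-\log\om)$. We abbreviate
\[
 S(\vp;\cO):=S\big(\vp\rest\cA(\cO)\,\big\|\,\om_0\rest\cA(\cO)\big).
\]

Following an observation of Marolf, Minic and Ross \cite{MMR}, Casini \cite{Cas} interpreted Bekenstein's bound as the positivity of this quantity. The energy is then replaced by the modular energy, which for bounded regions is explicitly known only in special cases. To limit the information that can be read in $\cO$ one needs an {\it upper} bound on $S(\vp;\cO)$; compare the discussion by Hayden and Wang \cite{HW}.

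The closest earlier result is due to Longo \cite{Lon}. He proved $S(\vp;\cO)\le2\pi RE$ for vector states of the vacuum sector that are strictly localized in $\cO$, with $2R$ the width of $\cO$. Hollands and Longo \cite{HL} extended this to localized charges and to approximately localized states. Their bound has additional terms depending on the statistical dimension and on the quality of the localization.

Theorem~\ref{bek} below has no localization hypothesis and no additional terms. To our knowledge no such bound was available with any finite constant. The localization hypothesis cannot be removed for free: the results just quoted hold in every dimension, whereas \eqref{main} has no analogue for $s=2$. Our constant is larger than $2\pi$, and we do not determine the best one.

\subsection{Description of Contents}

Chapter 2 bounds the Dirichlet integral of $\bx\mapsto\vp(\al_\bx(A))$ by the energy of $\vp$ times the norm of the commutator of $A$ with its derivative. The reason is that unitaries acting at many spacelike separated places extract lightlike momentum additively, and cannot extract more than is present. This is a passivity argument in the spirit of \cite{PW}, and the outcome resembles the Gaussian domination of \cite{FSS}. It sharpens an estimate of Buchholz \cite{Buc}, who showed that for states of bounded energy the Fourier transform of this function is square integrable with the weight $|\mathbf p|^{s+1+\eps}$. We obtain the weight $|\mathbf p|^2$.

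For $s\ge3$, a bounded Lipschitz function with finite Dirichlet integral has a limit at infinity. In Chapter 3 this yields the vacuum.

Chapter 4 proves the Bekenstein bound. The main step starts from a local event with vacuum probability $e^{-z}$ and takes the logarithm of a suitable average of its translates. The resulting observable separates the event from the vacuum by an amount of order $z$. Yet its commutator with its derivative is only of order $z$, where the naive estimate gives $z^2$. Chapter 2 then leads to $z^2\le CzRE$, and tensor powers turn this into a bound on the relative entropy.

Chapter 5 draws the consequences for local equivalence, for the number of distinguishable states, and for local perturbations of the Hamiltonian.

\section{Energy and the Variation of Expectation Values}

\subsection{A Gradient Estimate}

We call $A$ a {\it differentiable element} of $\cA(\cO)$ if $x\mapsto\al_x(A)$ is continuously differentiable in norm and $\cA(\cO)$ contains $A$ together with all its derivatives
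\[
 \partial_eA:=\frac d{dt}\al_{te}(A)\Big|_{t=0},\qquad e\in\bR^{1+s}.
\]
For example, let $A\in\cA(\cO_R)$ and let $w$ be a Lipschitz function vanishing outside $\cO_\ell$. Since $y\mapsto w(\,\cdot-y)$ is continuously differentiable in $L^1$, the operator $\int w(x)\al_x(A)\,dx$ is a differentiable element of $\cA(\cO_{R+\ell})$. Its derivative along $e$ is $-\int\partial_ew(x)\,\al_x(A)\,dx$.

Let $\mathcal L$ be the set of the $2s$ lightlike vectors $(1,\pm\mathbf e_j)$, where $\mathbf e_1,\dots,\mathbf e_s$ is the standard basis of $\bR^s$.

\begin{Prop}\label{grad}
Assume {\rm(I)} and {\rm(II)}. Let $A_1,\dots,A_N$ be selfadjoint differentiable elements of $\cA(\cO_r)$, and let $\gamma>0$ satisfy $\|[A_k,\partial_eA_k]\|\le\gamma$ for all $k$ and all $e\in\mathcal L$. For a state $\vp$ of finite energy put $F_k(\bx)=\vp(\al_\bx(A_k))$. Then
\[
 \int_{\bR^s}\max_k|\nabla F_k(\bx)|^2\,d\bx\ \le\ 2s\,\gamma\,(2r)^s\,\vp(H).
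\]
\end{Prop}

\begin{proof}
Fix $e\in\mathcal L$ and write $U(te)=e^{itK}$. By (II), $K\ge0$. Take finitely many points $\bx_i$ with mutual distances at least $2r$, indices $k(i)$ and real numbers $h_i$. Put
\[
 Y=\sum_ih_i\,\al_{\bx_i}(A_{k(i)}),\qquad Y'=\partial_eY .
\]
The double cones $\cO_r+\bx_i$ are mutually spacelike. Hence only the diagonal terms contribute to $[Y,Y']$, and $\|[Y,Y']\|\le\gamma\sum h_i^2$.

By Duhamel's formula the unitary $V=e^{iY}$ is differentiable, with
\[
 \partial_eV=iV\int_0^1e^{-i\lambda Y}Y'e^{i\lambda Y}d\lambda .
\]
So $V$ maps $\dom K$ into itself, and $i[K,V]=\partial_eV$ there. For a unit vector $\psi\in\dom K$ we obtain
\begin{align*}
 0\le\langle V\psi,KV\psi\rangle
 &=\langle\psi,K\psi\rangle+\int_0^1\langle\psi,e^{-i\lambda Y}Y'e^{i\lambda Y}\psi\rangle\,d\lambda\\
 &\le\langle\psi,K\psi\rangle+\langle\psi,Y'\psi\rangle+\frac\gamma2\sum_ih_i^2,
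\end{align*}
because $\|e^{-i\lambda Y}Y'e^{i\lambda Y}-Y'\|\le\lambda\|[Y,Y']\|$. The inequality extends to $\dom K^{1/2}$ by continuity and then to mixtures, so it holds for $\vp$. Choosing $h_i=-\gamma^{-1}\vp(\al_{\bx_i}(\partial_eA_{k(i)}))$ gives
\[
 \sum_i\vp\big(\al_{\bx_i}(\partial_eA_{k(i)})\big)^2\le2\gamma\,\vp(K).
\]

Let $m_e(\bx)=\max_k\vp(\al_\bx(\partial_eA_k))^2$. As the indices $k(i)$ were arbitrary, the sum of $m_e$ over any translate of the lattice $(2r\mathbb Z)^s$ is at most $2\gamma\vp(K)$. Integrating over a cell of the lattice,
\[
 \int m_e(\bx)\,d\bx\le2\gamma(2r)^s\vp(K).
\]

For $e_\pm=(1,\pm\mathbf e_j)$ we have $\partial_j=\frac12(\partial_{e_+}-\partial_{e_-})$, and therefore $\max_k(\partial_jF_k)^2\le\frac12(m_{e_+}+m_{e_-})$. The expectation values of the corresponding generators $H\mp P_j$ add up to $2\vp(H)$. Thus $\int\max_k(\partial_jF_k)^2\le2\gamma(2r)^s\vp(H)$, and it remains to sum over $j$.
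\end{proof}

The condition $s\ge3$ enters our proofs only through the following classical facts. We write $\sigma_s$ for the area of the unit sphere of $\bR^s$ and set $q=s/(s-2)$.

\begin{Lemma}\label{sob}
Let $F$ be a bounded real Lipschitz function on $\bR^s$ with $\nabla F\in L^2$. Then $F(\bx)$ has a limit $F_\infty$ as $|\bx|\to\infty$, and
\begin{equation}\label{sobolev}
 \|F-F_\infty\|_{2q}^2\le c_s\|\nabla F\|_2^2
\end{equation}
with a constant $c_s$ depending only on $s$. The mean $\bar F(\rho)$ of $F$ over the sphere $|\bx|=\rho$ satisfies
\begin{equation}\label{capacity}
 (s-2)\,\sigma_s\,\rho^{s-2}\,|\bar F(\rho)-F_\infty|^2\le\|\nabla F\|_2^2 .
\end{equation}
\end{Lemma}

\subsection{Appendix to Chapter 2}

\noindent{\it Proof of Lemma~\ref{sob}.}
Let $a_L$ be the mean of $F$ over the ball $|\bx|<L$. The Poincar\'e--Sobolev inequality states that the squared $L^{2q}$-norm of $F-a_L$ on this ball is at most $c_s\|\nabla F\|_2^2$, and by scaling $c_s$ does not depend on $L$. Let $F_\infty$ be a limit point of the bounded family $a_L$ as $L\to\infty$. Fatou's lemma gives \eqref{sobolev}. A Lipschitz function in $L^{2q}$ vanishes at infinity, so $F(\bx)\to F_\infty$.

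Integration along rays gives
\[
 |\bar F(\rho)-F_\infty|\le\int_{|\bx|>\rho}\frac{|\nabla F(\bx)|}{\sigma_s|\bx|^{s-1}}\,d\bx ,
\]
and \eqref{capacity} follows by the Cauchy--Schwarz inequality. \qed

\section{The Vacuum at Spacelike Infinity}

We now construct the state with which all others will be compared.

\begin{Thm}\label{vac}
Assume {\rm(I--III)}. There is a translation invariant state $\om_0$ of $\cA$ such that
\[
 \lim_{|\bx|\to\infty}\al_\bx(A)=\om_0(A)1\qquad\text{$\sigma$-weakly, for all }A\in\cA .
\]
It is normal on every $\cA(\cO)$. Its GNS representation $(\pi_0,\cH_0,\Omega)$ is irreducible and satisfies the spectrum condition, and the multiples of $\Omega$ are its only translation invariant vectors.
\end{Thm}

If $\cH$ already contains an invariant unit vector, the displayed formula shows that $\om_0$ is the state defined by that vector.

\begin{proof}
{\it Convergence.} Let $A=A^*\in\cA(\cO_R)$, let $g$ be a smooth probability density supported in $\cO_1$, and put $A_g=\int g(y)\al_y(A)\,dy$. This is a differentiable element of $\cA(\cO_{R+1})$ with
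\[
 \|[A_g,\partial_eA_g]\|\le2\|\partial_eg\|_1\|A\|^2.
\]
For $\vp$ of finite energy put $\vp_g=\int g(y)\,\vp\circ\al_y\,dy$. By Proposition~\ref{grad} and Lemma~\ref{sob}, the function $\vp_g(\al_\bx(A))=\vp(\al_\bx(A_g))$ has a limit at infinity.

As $\vp$ and $g$ vary, the $\vp_g$ are norm dense among the normal states. So the bounded family $\al_\bx(A)$ converges $\sigma$-weakly. By locality the limit lies in $\cM\cap\cM'$, and by (III) it is a scalar $\om_0(A)$. Linearity and norm continuity extend this to all of $\cA$. Clearly $\om_0$ is a state. It is invariant because each $\al_y$ is normal and commutes with the $\al_\bx$.

\smallskip
{\it Local normality.} Fix $g$, and let $M_\rho(A)$ be the mean of $\al_\bx(A_g)$ over $|\bx|=\rho$. Proposition~\ref{grad} and \eqref{capacity} give
\begin{equation}\label{rate}
 |\vp(M_\rho(A))-\om_0(A)|\le c\,\|A\|\,\rho^{1-s/2}\,\vp(H)^{1/2},\qquad A\in\cA(\cO_R),
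\end{equation}
where $c$ depends only on $s$, $R$ and $g$. Thus on $\cA(\cO_R)$ the state $\om_0$ is the norm limit of the normal states $\vp\circ M_\rho$, and so it is normal. It follows that $\pi_0$ is normal on each local algebra and that the representation $U_0$ defined by $U_0(x)\pi_0(A)\Omega=\pi_0(\al_x(A))\Omega$ is continuous.

\smallskip
{\it Spectrum condition.} We use the familiar argument with energy-decreasing operators, cf.\ \cite{BF,Buc}. Let $e$ lie in the forward light cone, and write $U(te)=e^{itK}$ and $U_0(te)=e^{itK_0}$. Take a Schwartz function $f$ such that $\hat f(k)=\int f(t)e^{itk}dt$ has compact support in $(-\infty,0)$.

For local $A$, the operator $B=\int f(t)\al_{te}(A)\,dt$ belongs to $\cA$ and lowers the spectral values of $K$ by at least some $\delta>0$. So do its translates. Let $\psi$ be a unit vector with bounded spectral support for $K$. Since $K\ge0$, there is an $n$ such that
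\[
 \|\al_{\bx_1}(B)\cdots\al_{\bx_n}(B)\psi\|^2=0\qquad\text{for all }\bx_1,\dots,\bx_n.
\]
Sending $\bx_1,\dots,\bx_n$ to infinity in this order gives $\om_0(B^*B)^n=0$. Hence $\hat f(K_0)\pi_0(A)\Omega=\pi_0(B)\Omega=0$, and so $K_0\ge0$.

\smallskip
{\it Uniqueness of $\Omega$ and irreducibility.} Let $B$ now be a differentiable element of some local algebra, and let $\psi\in\dom H$ be a unit vector. For the vectors $\chi=BU(-\bx)\psi$, both $\|\chi\|$ and $\|H\chi\|$ are bounded uniformly in $\bx$. Apply \eqref{rate} to them and let $|\bx|\to\infty$. For local $A$ this yields
\[
 \om_0\big(B^*(M_\rho(A)-\om_0(A))B\big)=O(\rho^{1-s/2}).
\]
The vectors $\pi_0(B)\Omega$ form a dense subspace, so $\pi_0(M_\rho(A))\to\om_0(A)1$ weakly as $\rho\to\infty$. If $\xi\in\cH_0$ is invariant, then
\[
 \langle\xi,\pi_0(A)\Omega\rangle=\langle\xi,\pi_0(M_\rho(A))\Omega\rangle\longrightarrow\langle\xi,\Omega\rangle\,\om_0(A),
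\]
and therefore $\xi\in\mathbb C\Omega$.

Finally, let $X\in\pi_0(\cA)'$. The function
\[
 \langle X\Omega,U_0(x)\pi_0(A)\Omega\rangle=\langle\pi_0(A^*)\Omega,U_0(-x)X^*\Omega\rangle
\]
has its spectrum in both the forward and the backward cone, so it is constant. Thus $X\Omega$ is invariant and hence a multiple of $\Omega$. Since $\Omega$ is cyclic, $X$ is a scalar.
\end{proof}

\section{The Bekenstein Bound}

\subsection{The Entropy--Energy Inequality}

We can now state the main result.

\begin{Thm}\label{bek}
Assume {\rm(I--III)} and $s\ge3$. Let $\vp$ be a state of finite energy and let $R>0$.
\begin{itemize}
\item[{\rm(a)}] We have
\[
 S(\vp;\cO_R)\le C_s\,R\,\vp(H),\qquad C_s=\frac{4\pi s\,6^s}{(s-2)\,\sigma_s}\,.
\]
In particular $C_3=648$.
\item[{\rm(b)}] There is a constant $C_s'$, depending only on $s$, such that for any points $\ba_k\in\bR^s$ with mutual distances at least $2R$,
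\[
 \Big(\sum_kS(\vp;\cO_R+\ba_k)^q\Big)^{1/q}\le C_s'\,R\,\vp(H),\qquad q=\frac s{s-2}\,.
\]
\end{itemize}
\end{Thm}

The proof rests on three lemmas. The point of the first is that its bound does not depend on the size of $\log B$.

\begin{Lemma}\label{log}
Let $B$ be a positive invertible differentiable element of $\cA(\cO)$. Then $Z=\log B$ is a differentiable element of $\cA(\cO)$. If $-aB\le\partial_eB\le aB$ for some $a>0$, then
\[
 \|[Z,\partial_eZ]\|\le\pi a .
\]
\end{Lemma}

\begin{proof}
The logarithm is continuously differentiable in norm on the positive invertible operators, and
\[
 \partial_eZ=\int_0^\infty(B+\lambda)^{-1}(\partial_eB)(B+\lambda)^{-1}d\lambda\ \in\cA(\cO).
\]
We rewrite this in a known way (cf.\ \cite{SBT}). The function $\mu(u)=\frac\pi2\cosh^{-2}(\pi u)$ has the Fourier transform $\int\mu(u)e^{iuv}du=\frac{v/2}{\sinh(v/2)}$. So for $b,c>0$,
\[
 \int_0^\infty\frac{d\lambda}{(b+\lambda)(c+\lambda)}=\frac{\log b-\log c}{b-c}
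 =\int_\bR\mu(u)\,b^{iu-1/2}c^{-iu-1/2}\,du .
\]
It follows that for every bounded $X$,
\[
 \int_0^\infty(B+\lambda)^{-1}X(B+\lambda)^{-1}d\lambda=\int_\bR\mu(u)\,B^{iu-1/2}XB^{-iu-1/2}\,du .
\]
This is immediate when $B$ has finite spectrum, and both sides are norm continuous in $B$.

Put $D=B^{-1/2}(\partial_eB)B^{-1/2}$, so that $\|D\|\le a$. Then $\partial_eZ=\int\mu(u)e^{iuZ}De^{-iuZ}du$. An integration by parts gives
\[
 i[Z,\partial_eZ]=\int\mu(u)\frac d{du}\big(e^{iuZ}De^{-iuZ}\big)du=-\int\mu'(u)\,e^{iuZ}De^{-iuZ}\,du .
\]
Since $\int|\mu'|=2\mu(0)=\pi$, the lemma follows.
\end{proof}

The second lemma converts an event that is rare in the vacuum into an observable to which Proposition~\ref{grad} can be applied efficiently.

\begin{Lemma}\label{test}
Let $z>0$, and let $Q\in\cA(\cO_R)$ satisfy $0\le Q\le1$ and $\om_0(Q)\le e^{-z}$. There is a selfadjoint differentiable element $Z$ of $\cA(\cO_{3R})$ with the following properties.
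\begin{itemize}
\item[{\rm(i)}] $\|[Z,\partial_eZ]\|\le2\pi z/R$ for all $e\in\mathcal L$.
\item[{\rm(ii)}] If $\vp$ is a state of finite energy, $0<\eps\le1$ and $|\bx|\le R$, then
\[
 \vp(\al_\bx(Z))-\om_0(Z)\ \ge\ z\Big(\vp(Q)-4\sqrt{\eps R\,\vp(H)}\Big)-(s+2)\log\frac2\eps\,.
\]
\end{itemize}
\end{Lemma}

\begin{proof}
Define
\[
 \tau(y)=\min\big\{1,\max\{0,\|y\|/R-1\}\big\},\qquad w(y)=e^{-z\tau(y)}-e^{-z}.
\]
The function $w$ is Lipschitz and takes values in $[0,1]$. It equals $1-e^{-z}$ on $\cO_R$ and vanishes outside $\cO_{2R}$. With $v$ the volume of $\cO_{2R}$, put
\[
 B=e^{-z}1+\frac1v\int w(y)\,\al_y(Q)\,dy,\qquad Z=\log B .
\]
Then $B\ge e^{-z}$, and $B$ is a differentiable element of $\cA(\cO_{3R})$.

\smallskip
(i) The vectors $e\in\mathcal L$ have $\|e\|=2$. Hence $|\partial_ew|\le\frac{2z}R(w+e^{-z})$ almost everywhere on $\cO_{2R}$, while $\partial_ew=0$ almost everywhere outside. Using $0\le Q\le1$ we find
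\[
 \pm\partial_eB\ \le\ \frac{2z}R\cdot\frac1v\int_{\cO_{2R}}(w(y)+e^{-z})\,\al_y(Q)\,dy\ \le\ \frac{2z}R\,B .
\]
Now apply Lemma~\ref{log}.

\smallskip
(ii) As $\om_0$ is invariant and locally normal, $\om_0(B)\le e^{-z}+\om_0(Q)\le2e^{-z}$. By Jensen's inequality,
\begin{equation}\label{upper}
 \om_0(Z)\le\log2-z .
\end{equation}

Let $\Lambda=\eps(\cO_R+\bx)$. Its points satisfy $\|y-\bx\|<R$ and $\|y\|\le2\eps R$. Its volume is $\kappa v$, where $\kappa=(\eps/2)^{s+1}$. Let $\bar Q$ be the mean of $\al_y(Q)$ over $\Lambda$. Then
\[
 \al_\bx(B)=e^{-z}+\frac1v\int w(y-\bx)\,\al_y(Q)\,dy\ \ge\ e^{-z}+(1-e^{-z})\,\kappa\,\bar Q .
\]
The function $t\mapsto\log(e^{-z}+(1-e^{-z})\kappa t)$ is concave on $[0,1]$. It equals $-z$ at $t=0$ and is at least $\log\kappa$ at $t=1$, so it is bounded below by $\log\kappa-z(1-t)$. Since the logarithm is operator monotone,
\begin{equation}\label{lower}
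 \al_\bx(Z)\ge\log\kappa-z(1-\bar Q).
\end{equation}

It remains to estimate $\vp(\bar Q)$. From $|e^{it}-1|^2\le2|t|$ and the spectrum condition we have $\|(U(-y)-1)\psi\|^2\le2\|y\|\,\|H^{1/2}\psi\|^2$. Therefore
\[
 |\vp(\al_y(Q))-\vp(Q)|\le2\sqrt{2\|y\|\,\vp(H)},
\]
first for vector states and then, by concavity of the square root, for mixtures. Thus $\vp(\bar Q)\ge\vp(Q)-4\sqrt{\eps R\,\vp(H)}$. Combining this with \eqref{upper}, \eqref{lower} and $\log(2/\kappa)\le(s+2)\log(2/\eps)$ proves (ii).
\end{proof}

The third lemma is the direct part of the quantum Stein lemma \cite{HP,JOPS}. We need it without any assumption of faithfulness or finiteness, and include its short derivation in Sec.~4.2.

\begin{Lemma}\label{stein}
Let $\vp,\om$ be normal states of a von Neumann algebra $\cN$, and let $0<r<S(\vp\|\om)\le\infty$. There are projections $Q_n$ in the von Neumann tensor powers $\cN^{\otimes n}$ such that $\om^{\otimes n}(Q_n)\le e^{-nr}$ and $\vp^{\otimes n}(Q_n)\to1$.
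\end{Lemma}

\noindent{\it Proof of Theorem~\ref{bek}.}
Put $E=\vp(H)$. Consider finitely many points $\ba_1,\dots,\ba_N$ as in (b); for (a) take $N=1$ and $\ba_1=0$. The states $\vp_k=\vp\circ\al_{\ba_k}$ have energy $E$, and
\[
 S_k:=S(\vp;\cO_R+\ba_k)=S(\vp_k;\cO_R)
\]
by the invariance of $\om_0$. We discard the indices with $S_k=0$ and choose numbers $0<r_k<S_k$.

The net $\cO\mapsto\cA(\cO)^{\otimes n}$, with the translations $U^{\otimes n}$, again satisfies (I--III). Theorem~\ref{vac} assigns a vacuum to it. This vacuum agrees with $\om_0^{\otimes n}$ on elementary tensors, and hence by normality on each local algebra. The states $\vp^{\otimes n}$ and $\vp_k^{\otimes n}$ have energy $nE$.

By Lemma~\ref{stein} there are projections $Q_{k,n}\in\cA(\cO_R)^{\otimes n}$ with
\[
 \om_0^{\otimes n}(Q_{k,n})\le e^{-nr_k},\qquad\lim_{n\to\infty}\vp_k^{\otimes n}(Q_{k,n})=1 .
\]
Apply Lemma~\ref{test} to $Q_{k,n}$ in the $n$-th tensor power, with $z=nr_k$, and call the resulting operator $Z_{k,n}$. The operators $A_{k,n}=(nr_k)^{-1/2}Z_{k,n}$ satisfy the hypotheses of Proposition~\ref{grad} with $r=3R$ and $\gamma=2\pi/R$. Define
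\[
 G_n(\bx)=n^{-1/2}\max_k\Big(\vp^{\otimes n}(\al_\bx(A_{k,n}))-\om_0^{\otimes n}(A_{k,n})\Big).
\]
This function is bounded and Lipschitz, and it vanishes at infinity by Theorem~\ref{vac}. Almost everywhere, the gradient of a maximum of finitely many $C^1$ functions is the gradient of one of them. Proposition~\ref{grad} therefore gives
\begin{equation}\label{dirichlet}
 \|\nabla G_n\|_2^2\le\frac1n\cdot2s\cdot\frac{2\pi}R\,(6R)^s\,nE=4\pi s\,6^sR^{s-1}E .
\end{equation}

On the other hand, apply Lemma~\ref{test}(ii) to $\vp_k^{\otimes n}$ with $\eps=n^{-2}$. For $|\bx-\ba_k|\le R$ it gives
\begin{equation}\label{height}
 G_n(\bx)\ \ge\ \sqrt{r_k}\,\Big(\vp_k^{\otimes n}(Q_{k,n})-4\sqrt{RE/n}-\frac{(s+2)\log(2n^2)}{nr_k}\Big).
\end{equation}
The right side tends to $\sqrt{r_k}$ as $n\to\infty$.

In case (a), insert \eqref{dirichlet} and \eqref{height} into \eqref{capacity} with $\rho=R$, and let $n\to\infty$. The result is
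\[
 (s-2)\,\sigma_s\,R^{s-2}\,r_1\le4\pi s\,6^sR^{s-1}E ,
\]
that is, $r_1\le C_sRE$. As $r_1<S_1$ was arbitrary, (a) follows.

In case (b) the open balls $|\bx-\ba_k|<R$ are disjoint, each of volume $\sigma_sR^s/s$. Since $s/q=s-2$, inequality \eqref{sobolev} yields in the same way
\[
 (\sigma_s/s)^{1/q}R^{s-2}\Big(\sum_kr_k^q\Big)^{1/q}\le c_s\cdot4\pi s\,6^sR^{s-1}E .
\]
Letting $r_k\to S_k$ proves (b) for finite families, and hence for all families. \qed

\bigskip\noindent{\bf Remarks Concluding Section 4.1}

\smallskip\noindent
(i) {\it The dimension.} Consider the free massless scalar field with $s\ge2$, and the coherent state with Cauchy data $(f,0)$, where $f\in C_0^\infty(\bR^s)$. Its energy is $\frac12\int|\nabla f|^2$. If $f=1$ on the ball $|\bx|\le R$, the restriction of this state to $\cA(\cO_R)$ does not otherwise depend on $f$, and it differs from the vacuum. For $s=2$ a logarithmic cutoff makes $\int|\nabla f|^2$ arbitrarily small. So in three spacetime dimensions (a) fails for every constant.

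\smallskip\noindent
(ii) {\it The exponents.} Passing to $n$ copies of a theory multiplies both entropy and energy by $n$, so no universal bound can grow more slowly than linearly in $RE$. Next take $s\ge3$ and $f(\bx)=f_0(\bx/L)$ in the preceding example, with $f_0=1$ on the unit ball. The energy is proportional to $L^{s-2}$, and of the order of $L^s$ disjoint unit balls carry the same positive relative entropy. Hence $q$ cannot be lowered in (b).

\smallskip\noindent
(iii) {\it The spectrum condition.} It is not enough to assume $H\ge0$. On the Bose Fock space over $L^2(\bR^s)$, let $H$ be the number operator, and let $\cA(\cO_R+x)$ be generated by the modes supported in the ball of radius $R$ about $\bx$. All the other assumptions hold. But a one-particle state supported in that ball has energy $1$ and infinite entropy relative to the Fock vacuum.

\smallskip\noindent
(iv) {\it Curved spacetimes.} The theorem applies to warped products $\bR^{1+s}\times\Sigma$ with metric $a^2\eta-h$, where $\eta$ is the Minkowski metric, $h$ is a Riemannian metric on $\Sigma$ and $a$ is a positive function on $\Sigma$. Causal curves project to causal curves of $\bR^{1+s}$, so the algebras of the regions $\cO\times\Sigma$ satisfy (I). Kaluza--Klein spacetimes and the Poincar\'e patch of anti-de\,Sitter space are examples, in representations satisfying (II) and (III). We make no claim for spacetimes without translation symmetry.

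\subsection{Appendix to Chapter 4}

\noindent{\it Proof of Lemma~\ref{stein}.}
We use a theorem of Ogata \cite{Oga}, which extends a matrix inequality of Audenaert et al.\ \cite{Aud}. It states that for positive normal functionals $\vp,\eta$ on any von Neumann algebra and $0\le t\le1$,
\[
 \tfrac12\big(\vp(1)+\eta(1)-\|\vp-\eta\|\big)\le\|\Delta_{\eta,\vp}^{t/2}\,\xi_\vp\|^2 .
\]
If $Q$ is the support projection of the positive part of $\vp-\eta$, the left side equals $\vp(1-Q)+\eta(Q)$.

Let $\nu$ be as in \eqref{defS}. As $t$ decreases from $1$ to $0$, the function $(\lambda^t-1)/t$ decreases from $\lambda-1$ to $\log\lambda$. By monotone convergence its integral tends to $-S(\vp\|\om)<-r$. So for some $t\in(0,1)$ we have $\int\lambda^td\nu<1-tr$, and therefore
\[
 \theta:=e^{tr}\int\lambda^td\nu<1.
\]

Apply Ogata's inequality to $\vp^{\otimes n}$ and $\eta=e^{nr}\om^{\otimes n}$, whose relative modular operator is $e^{nr}\Delta_{\om,\vp}^{\otimes n}$. We obtain projections $Q_n$ with
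\[
 \vp^{\otimes n}(1-Q_n)+e^{nr}\om^{\otimes n}(Q_n)\le\theta^n .
\]
These have the required properties. \qed

\section{Consequences for Charged States}

Relative entropy decreases under restriction to a subalgebra, and on an abelian algebra it is the classical relative entropy \cite{OP}. Restrict to the algebra generated by a projection $Q\in\cA(\cO_R)$. Theorem~\ref{bek}(a) then gives
\begin{equation}\label{rare}
 \vp(Q)\,\log\frac1{\om_0(Q)}\ \le\ C_sR\,\vp(H)+h(\vp(Q)),
\end{equation}
where $h(t)=-t\log t-(1-t)\log(1-t)\le\log2$. In words, an event that can be brought about in a region of radius $R$ with energy $E$ already occurs in the vacuum, with a probability that is at worst exponentially small in $RE$.

\subsection{Local Equivalence and the Selection Criterion}

Let $\cO\mapsto\fA(\cO)$ be a local net of unital $C^*$-algebras with a covariant action of the translations, and let $\fA$ be its quasilocal algebra. A representation $\pi$ of $\fA$ has {\it positive energy} if the translations are implemented in it as in (II). A {\it vacuum state} is an invariant state for which the canonical translations on the GNS space are continuous and satisfy the spectrum condition.

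\begin{Cor}\label{loceq}
Let $\pi$ be a factorial representation of positive energy. Then $\pi(\al_\bx(A))$ converges weakly to $\om_\pi(A)1$ as $|\bx|\to\infty$, where $\om_\pi$ is a pure vacuum state of $\fA$. On every $\fA(\cO)$, the representation $\pi$ is quasi-equivalent to the GNS representation of $\om_\pi$.

In particular, if $\fA$ has only one vacuum state, then all its factorial representations of positive energy are locally quasi-equivalent.
\end{Cor}

\begin{proof}
The net $\cA(\cO)=\pi(\fA(\cO))''$ satisfies (I--III). Put $\om_\pi=\om_0\circ\pi$. Since $\pi_0$ is locally normal, $\pi_0(\pi(\fA(\cO)))''=\pi_0(\cA(\cO))$. Hence $\pi_0\circ\pi$ is irreducible and is the GNS representation of $\om_\pi$.

Suppose that a projection $Q\in\cA(\cO_R)$ has $\om_0(Q)=0$. By \eqref{rare}, $\vp(Q)=0$ for every state of finite energy, and so $Q=0$. Thus $\pi_0$ is faithful as well as normal on each $\cA(\cO)$. This is the asserted quasi-equivalence.
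\end{proof}

If the Hilbert spaces are separable and the local algebras properly infinite, then by locality their commutants are properly infinite too, and the quasi-equivalence is a unitary equivalence. This is the local equivalence postulated in \cite[Sec.~1.1]{GLRV}.

The next statement is a weak form of the selection criterion that every charge obeys, including electric charge.

\begin{Cor}\label{far}
Assume {\rm(I--III)} and fix a double cone $\cO$.
\begin{itemize}
\item[{\rm(a)}] As $|\bx|\to\infty$, we have $S(\vp;\cO+\bx)\to0$ for every state of finite energy, and $\|(\vp-\om_0)\rest\cA(\cO+\bx)\|\to0$ for every normal state.
\item[{\rm(b)}] Every weak$^*$ limit on $\cA$ of states with uniformly bounded mean energy is normal on $\cA(\cO)$.
\end{itemize}
\end{Cor}

\begin{proof}
It suffices to treat $\cO=\cO_R$.

(a) If the first claim failed, there would be infinitely many points at mutual distances at least $2R$ where the entropy exceeds some $\delta>0$. This contradicts Theorem~\ref{bek}(b). The second claim follows from Pinsker's inequality $\|\vp-\om\|^2\le2S(\vp\|\om)$ \cite{OP} and the density of the states of finite energy.

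(b) Let $E$ bound the energies. By \eqref{rare}, the limit state $\vp$ satisfies
\[
 \vp(Q)\log(1/\om_0(Q))\le C_sRE+\log2
\]
for every projection $Q\in\cA(\cO_R)$. If a net of projections $Q_i$ decreases to $0$, then $\om_0(Q_i)\to0$ and hence $\vp(Q_i)\to0$. So $\vp$ is completely additive, and therefore normal.
\end{proof}

Part (b) applies, for instance, to the states obtained by sending a compensating charge to spacelike infinity, as in \cite[Sec.~3.4]{GLRV}, whenever this can be done with bounded energy.

\subsection{Counting States and Perturbing the Hamiltonian}

We return to Bekenstein's original question of how much information a bounded region can hold.

\begin{Cor}\label{count}
Assume {\rm(I--III)}, and let $\vp_1,\dots,\vp_N$ be states of finite energies $E_1,\dots,E_N$.
\begin{itemize}
\item[{\rm(a)}] If there are mutually orthogonal projections $Q_i\in\cA(\cO_R)$ with $\vp_i(Q_i)=1$, then $\sum_ie^{-C_sRE_i}\le1$. In particular $\log N\le C_sR\max_iE_i$.
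\item[{\rm(b)}] For probabilities $p_i$ and $\bar\vp=\sum p_i\vp_i$, the Holevo information available in $\cO_R$ satisfies
\[
 \sum_ip_i\,S(\vp_i\|\bar\vp)_{\cA(\cO_R)}\le C_sR\sum_ip_iE_i .
\]
\end{itemize}
\end{Cor}

\begin{proof}
(a) By \eqref{rare}, $\om_0(Q_i)\ge e^{-C_sRE_i}$, and $\sum_i\om_0(Q_i)\le1$.

(b) Combine Theorem~\ref{bek}(a) with Donald's identity \cite{OP},
\[
 \sum_ip_iS(\vp_i\|\om_0)=\sum_ip_iS(\vp_i\|\bar\vp)+S(\bar\vp\|\om_0).\qedhere
\]
\end{proof}

The states may also be drawn from different sectors with the same vacuum $\om_\pi$, since Corollary~\ref{loceq} identifies the local algebras of those sectors. Nothing is assumed about how or where the states were prepared, and the number of species does not enter.

Dually, the vacuum distribution of a local observable controls how far it can lower the energy in every sector.

\begin{Cor}
Assume {\rm(I--III)}. If $V=V^*\in\cA(\cO_R)$ and $\beta=C_sR$, then
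\[
 H+V\ge-\beta^{-1}\log\om_0(e^{-\beta V}).
\]
\end{Cor}

\begin{proof}
Let $\vp$ be a state of finite energy. The Gibbs variational inequality on the abelian algebra generated by $V$ gives
\[
 -\beta\vp(V)-\log\om_0(e^{-\beta V})\le S(\vp;\cO_R)\le\beta\vp(H).\qedhere
\]
\end{proof}

It remains open whether $C_3$ can be replaced by Bekenstein's value $2\pi$ for all states.

\begin{thebibliography}{99}

\bibitem{Ara} H. Araki, ``Relative entropy for states of von Neumann algebras II'', Publ. RIMS {\bf 13}, 173 (1977)

\bibitem{Aud} K.M.R. Audenaert et al., ``Discriminating states: the quantum Chernoff bound'', Phys. Rev. Lett. {\bf 98}, 160501 (2007)

\bibitem{Bek} J.D. Bekenstein, ``Universal upper bound on the entropy-to-energy ratio for bounded systems'', Phys. Rev. D {\bf 23}, 287 (1981)

\bibitem{Bor} H.-J. Borchers, ``Local rings and the connection of spin with statistics'', Commun. Math. Phys. {\bf 1}, 281 (1965)

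\bibitem{BHS} H.-J. Borchers, R. Haag, B. Schroer, ``The vacuum state in quantum field theory'', Nuovo Cimento {\bf 29}, 148 (1963)

\bibitem{Buc} D. Buchholz, ``Harmonic analysis of local operators'', Commun. Math. Phys. {\bf 129}, 631 (1990)

\bibitem{BF} D. Buchholz, K. Fredenhagen, ``Locality and the structure of particle states'', Commun. Math. Phys. {\bf 84}, 1 (1982)

\bibitem{BW} D. Buchholz, R. Wanzenberg, ``The realm of the vacuum'', Commun. Math. Phys. {\bf 143}, 577 (1992)

\bibitem{Cas} H. Casini, ``Relative entropy and the Bekenstein bound'', Class. Quantum Grav. {\bf 25}, 205021 (2008)

\bibitem{DHR} S. Doplicher, R. Haag, J.E. Roberts, ``Local observables and particle statistics I'', Commun. Math. Phys. {\bf 23}, 199 (1971)

\bibitem{Dyb} W. Dybalski, ``A sharpened nuclearity condition and the uniqueness of the vacuum in QFT'', Commun. Math. Phys. {\bf 283}, 523 (2008)

\bibitem{FSS} J. Fr\"ohlich, B. Simon, T. Spencer, ``Infrared bounds, phase transitions and continuous symmetry breaking'', Commun. Math. Phys. {\bf 50}, 79 (1976)

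\bibitem{GLRV} D. Guido, R. Longo, J.E. Roberts, R. Verch, ``Charged sectors, spin and statistics in quantum field theory on curved spacetimes'', Rev. Math. Phys. {\bf 13}, 125 (2001), math-ph/9906019

\bibitem{Haag} R. Haag, Local quantum physics, 2nd ed., Springer, Berlin, 1996

\bibitem{HW} P. Hayden, J. Wang, ``What exactly does Bekenstein bound?'', arXiv:2309.07436

\bibitem{HP} F. Hiai, D. Petz, ``The proper formula for relative entropy and its asymptotics in quantum probability'', Commun. Math. Phys. {\bf 143}, 99 (1991)

\bibitem{HL} S. Hollands, R. Longo, ``Bekenstein bound for approximately local charged states'', arXiv:2501.03849

\bibitem{JOPS} V. Jak\v si\'c, Y. Ogata, C.-A. Pillet, R. Seiringer, ``Quantum hypothesis testing and non-equilibrium statistical mechanics'', Rev. Math. Phys. {\bf 24}, 1230002 (2012)

\bibitem{Lon} R. Longo, ``A Bekenstein-type bound in QFT'', arXiv:2409.14408

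\bibitem{MMR} D. Marolf, D. Minic, S.F. Ross, ``Notes on spacetime thermodynamics and the observer dependence of entropy'', Phys. Rev. D {\bf 69}, 064006 (2004)

\bibitem{Oga} Y. Ogata, ``A generalization of Powers--St{\o}rmer inequality'', Lett. Math. Phys. {\bf 97}, 339 (2011)

\bibitem{OP} M. Ohya, D. Petz, Quantum entropy and its use, Springer, Berlin, 1993

\bibitem{PW} W. Pusz, S.L. Woronowicz, ``Passive states and KMS states for general quantum systems'', Commun. Math. Phys. {\bf 58}, 273 (1978)

\bibitem{SBT} D. Sutter, M. Berta, M. Tomamichel, ``Multivariate trace inequalities'', Commun. Math. Phys. {\bf 352}, 37 (2017)

\end{thebibliography}
\end{document}
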